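\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{i)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\partial_{\bar z}}
\newcommand{\n}{\boldsymbol{n}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\Err}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}

\title{The continuum limit of graphene quantum dots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the tight-binding model of graphene on a planar domain of
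generic shape converges, as the bond length $\eps$ tends to zero, to a
self-adjoint Dirac operator with alternating zigzag boundary conditions. On
a smooth, bounded, simply connected domain, the absolutely continuous
spectrum of the limit is the whole real line. We also obtain a two-term
formula for the number of edge states, with an explicit second term of
order $\log^2\eps$.
\end{abstract}

\maketitle

\section{Introduction}
We study an electron hopping on a piece of honeycomb lattice that fills a
bounded domain $\Omega\subset\R^2=\C$. Let $e_j=e^{2\pi ij/3}$, $j=0,1,2$,
and let $\Lambda_\eps$ be any translate of the triangular lattice generated
by the vectors $\eps(e_j-e_k)$. The hexagon with centre $c\in\Lambda_\eps$
consists of the $A$-atoms $c+\eps e_j$ and the $B$-atoms $c-\eps e_j$. The
\emph{flake} $\Omega_\eps$ is the set of atoms of all hexagons with centre in
$\Omega$. Its Hamiltonian $H=H_\eps$ acts on $\ell^2(\Omega_\eps)$ by
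\[
(Hf)(z)=\frac{2}{3\eps}\sum_{w\in\Omega_\eps,\ |w-z|=\eps}f(w).
\]

Let $\boldsymbol k=(0,4\pi/(3\sqrt3))$, so that
$e^{i\boldsymbol k\cdot e_j}=e_j$. Put
$\beta(z)=e^{-i\boldsymbol k\cdot z/\eps}$ on $A$-atoms and
$\beta(z)=-ie^{-i\boldsymbol k\cdot z/\eps}$ on $B$-atoms. For a spinor
$\varphi$, we write $\beta\varphi$ for the function equal to $\beta\varphi_1$
on $A$-atoms and to $\beta\varphi_2$ on $B$-atoms. Away from the boundary,
Taylor's formula gives
\begin{equation}\label{taylor}
H(\beta\varphi)=\beta\,T\varphi+O(\eps|\nabla^2\varphi|),\qquad
T=-i\boldsymbol\sigma\cdot\nabla
=-2i\begin{pmatrix}0&\partial_z\\ \db&0\end{pmatrix}.
\end{equation}
The complex conjugate of \eqref{taylor} describes the second valley. The
question is which boundary condition the lattice imposes on $T$.

Benguria, Fournais, Stockmeyer and Van Den Bosch \cite{BFSV} considered the
conditions
$(\cos\eta\,\boldsymbol\sigma\cdot\boldsymbol t+\sin\eta\,\sigma_3)\psi=\psi$
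used to model graphene quantum dots, $\boldsymbol t$ being the unit tangent.
They proved self-adjointness in $H^1$, and hence discreteness of the
spectrum, when $\cos\eta$ has no zeros. For the zigzag conditions,
$\cos\eta=0$, zero belongs to the essential spectrum \cite{Schmidt,FS}.
Akhmerov and Beenakker \cite{AB} counted the modes of straight periodic edges
and predicted that the lattice selects a zigzag condition in every direction
not parallel to a bond. They also predicted the density of edge states.
Fefferman, Fliss and Weinstein \cite{FFW} rigorously classified the zero
modes of half-planes with rational slope. For bounded flakes of general
shape, the passage to the Dirac operator has to our knowledge been only
formal (see also \cite{BSVV}). Here we prove both predictions of \cite{AB},
and we show that the limit behaves very differently from the operators of
\cite{BFSV}.

Let $\n$ be the outward normal. We call a bounded Lipschitz domain
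\emph{admissible} if there is a finite set $Z$ such that
$\partial\Omega\setminus Z$ consists of $C^1$-arcs, on each of which the
functions $\n\cdot e_j$ have no zeros and the functions $\n\cdot(e_j-e_k)$ do
not take both signs. Examples are analytic domains, strictly convex
$C^1$-domains, polygons with no side parallel to a bond and, by Sard's
theorem, almost every rotation of any $C^2$-domain. Let $\Gamma_A$
(resp.\ $\Gamma_B$) be the part of $\partial\Omega\setminus Z$ where $\n$
makes an angle less than $\pi/6$ with one of the $e_j$ (resp.\ $-e_j$). Let
$D$ act as $T$ on
\[
\Dom(D)=\{\psi\in L^2(\Omega,\C^2)\mid T\psi\in L^2,\
\psi_2=0\text{ on }\Gamma_A,\ \psi_1=0\text{ on }\Gamma_B\}.
\]
Here $u=0$ on $\Sigma$ means that $\zeta u\in H^1_0(\Omega)$ for every
$\zeta\in C_0^\infty(\R^2)$ whose support meets $\partial\Omega$ only in
$\Sigma$. The operator for both valleys is $\mathbf D=D\oplus\overline D$,
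where $\overline D\psi=\overline{D\bar\psi}$.

For $\Phi=(\varphi,\varphi')\in C_c(\Omega,\C^4)$ put
$J_\eps\Phi=(3\sqrt3/2)^{1/2}\eps\,(\beta\varphi+\bar\beta\varphi')$. Given a
bounded family $f_\eps\in\ell^2(\Omega_\eps)$ and $\Psi\in L^2(\Omega,\C^4)$,
we write $f_\eps\rightharpoonup\Psi$ if
$\langle J_\eps\Phi,f_\eps\rangle\to\langle\Phi,\Psi\rangle$ for all such
$\Phi$. We write $f_\eps\to\Psi$ if in addition
$\norm{f_\eps}\to\norm\Psi$.

\begin{theorem}\label{thm:limit}
Let $\Omega$ be admissible. Then $D$ is self-adjoint. If $f_\eps\to\Psi$ as
$\eps\to0$, then $\phi(H_\eps)f_\eps\to\phi(\mathbf D)\Psi$ for every bounded
continuous function $\phi$ on $\R$.
\end{theorem}

\begin{theorem}\label{thm:spectrum}
Let $\Omega$ be admissible and simply connected, with $\Gamma_A$ and
$\Gamma_B$ both nonempty (which is automatic if $\partial\Omega$ is $C^1$).
Then $\sigma_{\rm ac}(D)=\R$ and $\sigma_{\rm sc}(D)=\varnothing$. Each
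bounded interval contains at most finitely many eigenvalues of $D$, counted
with multiplicity.
\end{theorem}

An \emph{armchair point} is a point where $\partial\Omega$ is parallel to one
of the $e_j$. Let $N_\eps(E)$ be the number of eigenvalues of $H_\eps$ in
$[-E,E]$, with multiplicity.

\begin{theorem}\label{thm:count}
Let $\Omega$ be admissible with $C^2$-boundary. Let $m$ be the number of
armchair points, and assume that the curvature does not vanish at any of
them. Then, for fixed $\lambda>0$ and $\gamma\ge0$, as $\eps\to0$,
\[
N_\eps(\lambda\eps^\gamma)
=\frac{2}{3\sqrt3\,\eps}\int_{\partial\Omega}\min_j|\n\cdot e_j|
\;-\;\frac{m}{\pi^2}\Bigl(\gamma+\frac14\Bigr)\log^2\eps+o(\log^2\eps).
\]
\end{theorem}

\begin{remark}
By Theorems \ref{thm:limit} and \ref{thm:spectrum}, the number of eigenvalues
of $H_\eps$ in any fixed open interval tends to infinity. Thus the levels of,
say, a circular flake do not converge to those of any operator with discrete
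spectrum.
\end{remark}

\begin{remark}
The first term in Theorem \ref{thm:count} is the integral of the density
predicted in \cite[(3.16)]{AB}. The second shows that, for
$0\le\gamma<\gamma'$, the interval $(\eps^{\gamma'},\eps^\gamma]$ contains
$(\frac{m}{2\pi^2}(\gamma'-\gamma)+o(1))\log^2\eps$ eigenvalues. This
corresponds to the density of states
\[
\frac{m}{2\pi^2}\,\frac{\log(1/\eps)}{E}.
\]
A $1/E$ law was found heuristically and numerically by Wimmer, Akhmerov and
Guinea \cite{WAG}, without the divergent prefactor. Our remainder is too
large to give the density in an interval of fixed size.
\end{remark}

\begin{remark}
Theorem \ref{thm:limit} also holds for the flake made of the atoms in
$\Omega$ with at least two neighbours in $\Omega$. Near a point of
$\Gamma_A\cup\Gamma_B$ this rule gives the flake of a translate
$\Omega\mp\eps e_j$, and the boundary estimate in the proof is local and
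uniform under translations. The absence of dangling atoms matters: if they
are kept, the edge states depend on the arithmetic of the slope \cite{FFW}.
\end{remark}

Section \ref{sec:limit} proves Theorem \ref{thm:limit}. The main step is a
discrete Hardy inequality, which holds on one of the two sublattices and
needs no periodicity of the edge. In Section \ref{sec:spectrum} we show that
multiplication by a suitable phase acts on $D$ as a dilation, up to compact
errors, and deduce Theorem \ref{thm:spectrum}. In Section \ref{sec:count} we
multiply $H$ on both sides by a harmonic exponential weight and count the
small eigenvalues by a trace formula. Exponential weights were used to count
small singular values of semiclassical $\bar\partial$-operators by Hitrik,
Sj\"ostrand and Vogel \cite{HSV}.

\section{Self-adjointness and convergence}\label{sec:limit}
Throughout, $d(z)=\dist(z,\partial\Omega)$, and $\deg z$ is the number of
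neighbours of the atom $z$ in the flake. We set $\tau=1$ on $A$-atoms and
$\tau=-1$ on $B$-atoms, so that $\tau H=-H\tau$. We fix a smooth
$\vartheta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. Constants never depend on $\eps$, which is assumed small, or on
the translate $\Lambda_\eps$. The model is invariant under rotation by
$2\pi/3$ and under $z\mapsto\bar z$, while $z\mapsto-z$ exchanges the roles
of $A$ and $B$.

\subsection{General considerations}
We begin with the continuum operator.

\begin{lemma}\label{lem:bc}
Let $u,\db u\in L^2(\Omega)$ and let $\Sigma\subset\partial\Omega$ be
relatively open. The following conditions, each required for all
$\zeta\in C_0^\infty(\R^2)$ whose support meets $\partial\Omega$ only in
$\Sigma$, are equivalent:
\[
\text{\rm i) }\zeta u\in H^1_0(\Omega);\qquad
\text{\rm ii) }\zeta u/d\in L^2(\Omega);\qquad
\text{\rm iii) }\int_\Omega\db(\zeta u)=0.
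\]
The same holds with $\partial_z$ in place of $\db$.
\end{lemma}
\begin{proof}
Hardy's inequality shows that i) implies ii). Under ii), multiply $\zeta u$
by $1-\vartheta(d/s)$ and let $s\to0$ to obtain iii). Under iii), applied to
$\zeta$ times arbitrary test functions, the extension of $\zeta u$ by zero
has its $\db$-derivative in $L^2(\R^2)$. It therefore lies in $H^1(\R^2)$,
which gives i).
\end{proof}

\begin{lemma}\label{lem:sa}
The operator $D$ is self-adjoint.
\end{lemma}
\begin{proof}
Let $\psi\in\Dom(D^*)$, so that $T\psi=D^*\psi\in L^2$. Test against
$(0,\zeta)$, where the support of $\zeta$ meets $\partial\Omega$ only in
$\Gamma_B$. This gives condition iii) for $\psi_1$ on $\Gamma_B$. Likewise
$\psi_2=0$ on $\Gamma_A$. Hence $D^*\subset D$.

To prove symmetry, we must show that $\int_\Omega g=0$, where $g=\db v\in
L^1(\Omega)$ and $v=\varphi_1\bar\psi_2$ with $\varphi,\psi\in\Dom(D)$.
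Extend $v$ and $g$ by zero. Near each point of $\partial\Omega\setminus Z$
one factor of $v$ is locally in $H^1_0(\Omega)$, so $\db v=g$ in
$\C\setminus Z$. Thus
\[
h(z)=v(z)-\frac1\pi\int_\Omega\frac{g(w)}{z-w}\,d^2w
\]
is holomorphic outside $Z$. Being locally integrable, it has at most simple
poles. Let $z\to p\in Z$ along the axis of an exterior cone. Then $v(z)=0$
and $|z-p|/|z-w|$ is bounded uniformly in $w\in\Omega$. By dominated
convergence, $(z-p)h(z)\to0$. So $h$ is entire. It vanishes at infinity,
hence identically, and $\int g=-\pi\lim_{z\to\infty}zh(z)=0$.
\end{proof}

\subsection{The lattice below a graph}\label{sec:graph}
We use the coordinates $z=z_0+\eps(3y+i\sqrt3x)/2$ with $z_0\in\Lambda_\eps$,
in which $\Lambda_\eps=\{(x,y)\in\Z^2\mid x\equiv y \bmod 2\}$. In this
subsection
\[
\Omega=\{y<g(x)\},\qquad g\in C^1(\R),\quad |g'|\le1/2 .
\]
The results will be applied to functions supported near a boundary point,
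after extending the local graph linearly. If $\theta$ is the angle between
$\n$ and $e_0$, then $|g'|=\tan\theta/\sqrt3$. Thus $\Gamma_A$ corresponds to
$|g'|<1/3$.

The set $F=\Lambda_\eps\cap\Omega$ is stable under subtraction of
$(\pm1,1)$. Give the label $c$ both to the $A$-atom $c+\eps e_0$ and to the
$B$-atom $c-\eps e_0$. The $A$-atom $c$ is in the flake if and only if
$c\in F$. The $B$-atom $c$ is in the flake if and only if at least one of
$c-(\pm1,1)$ is in $F$.

Let $f$ be a finitely supported function on the $B$-atoms of the flake,
extended by zero. Its sums over the neighbours of the $A$-atom $c$ and over
the hexagon $c$ are, respectively,
\begin{align*}
\alpha(c)&=f(c+(1,1))+f(c+(-1,1))+f(c+(0,2)),\\
\alpha'(c)&=f(c+(1,1))+f(c+(-1,1))+f(c).
\end{align*}
Give the $B$-atom $(x,y)$ the colour $x\bmod3$. Each of these triples
contains one atom of each colour. For $c\in F$, let $U(c)\in\C^3$ list the
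values of $f$ on the hexagon $c$, ordered by colour.

Let $(x,t(x))$ be the highest point of $F$ in column $x$, so that
$|t(x+1)-t(x)|=1$. We identify $\Z\times\N_0$ with $F$ by
$(x,l)\mapsto(x,t(x)-2l)$, and write $\nabla U$ for the differences of $U$
along the edges of $\Z\times\N_0$. We call $c\in F$ a \emph{peak} if neither
of $c+(\pm1,1)$ is in $F$. We call $c\notin F$ \emph{exceptional} if both of
$c\pm(2,0)$ are in $F$, or if one of $c+(\pm3,1)$ is in $F$.

\begin{lemma}\label{lem:energy}
If $\alpha$ vanishes at all exceptional points, then
\[
\sum|\nabla U|^2+\sum_{c\text{ \rm peak}}|f(c)|^2\lesssim\eps^2\norm{Hf}^2 .
\]
\end{lemma}
\begin{proof}
Expanding the squares shows that
$\sum_{\Lambda_\eps}|\alpha|^2=\sum_{\Lambda_\eps}|\alpha'|^2$. Let
$c\notin F$ and $\alpha(c)\ne0$. We have $f(c+(0,2))=0$, and
$f(c+(\pm1,1))=0$ unless $c\pm(2,0)\in F$. Since $c$ is not exceptional,
exactly one of $c\pm(2,0)$ is in $F$, say $c+(2,0)$. Put
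$c'=c+(1,1)\notin F$. As $c+(3,1)\notin F$, we have $f(c+(2,2))=0$, and so
\[
\alpha'(c')=f(c')=\alpha(c).
\]
The map $c\mapsto c'$ is injective, because $c$ is the only one of the points
$c'-(\pm1,1)$ outside $F$. Hence
$\sum_{c\notin F}|\alpha|^2\le\sum_{c\notin F}|\alpha'|^2$, and therefore
\[
\sum_F|\alpha'|^2\le\sum_F|\alpha|^2=\tfrac94\eps^2\norm{Hf}^2 .
\]
Suppose that $c$ and $\tilde c=c+(\pm1,1)$ lie in $F$. The triple defining
$\alpha(c)$ shares two atoms with each of the hexagons $c$ and $\tilde c$, so
\[
|U(c)-U(\tilde c)|\le|\alpha'(c)-\alpha(c)|+|\alpha(c)-\alpha'(\tilde c)|.
\]
Each edge of $\Z\times\N_0$ consists of one or two such steps. Finally, at a
peak $f(c+(0,2))=0$, so $f(c)=\alpha'(c)-\alpha(c)$.
\end{proof}

The next proposition collects what we need about the edge.

\begin{proposition}\label{prop:edge}\
\begin{enumerate}
\item If $g'\ge0$ and $\sigma\le1-3g'\le2\sigma$ for some $\sigma>0$, then
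$\norm{f/(d+\eps/\sigma)}\lesssim\norm{Hf}$, uniformly in $\sigma$.
\item Let $\mathcal X$ be the set of $B$-atoms with $d\le b$ in a strip of
width $a$ parallel to $e_0$. Let $\nu$ be the number of exceptional points
within distance $3\eps$ of $\mathcal X$. A space of functions supported in
$\mathcal X$ on which $\norm{Hf}\le\mu\norm f$ has dimension at most
$\nu+C(1+\mu a)(1+\mu b)$.
\item If $g$ is monotone and $|g'|\le1/3$ along an arc $\Sigma$, then
\[
\sum\tau(z)(3-\deg z)=\frac{2}{\sqrt3\,\eps}\int_\Sigma\min_j|\n\cdot e_j|+O(1),
\]
where the sum is over the atoms in the columns that meet $\Sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
i) Since $0\le g'<1/3$, there are no exceptional points. Put
$\omega(x)=(x-3g(x))/2$ and $x_k=\omega^{-1}(k)$ for $k\in\Z$. Let
$x\in[x_{k-1}-1,x_k)$ be an integer with $x\equiv2k\bmod3$, and let
$y=(x-2k)/3$. Then $(x,y)\in F$ because $\omega(x)<k$. Also
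$(x+1,y+1)\notin F$ because $\omega(x+1)\ge k-1$, and $(x-1,y+1)\notin F$ by
monotonicity. So $(x,y)$ is a peak of colour $2k$. The interval
$[x_{k-1}-1,x_k)$ has length between $\max(3,1/\sigma)$ and $1+2/\sigma$.
Consequently every block $I$ of $\ell=\lceil10/\sigma\rceil$ consecutive
columns contains $\gtrsim\ell$ peaks of each colour.

Let $P_i$ be the set of columns with a peak of colour $i$. For $x\in P_i$,
$U_i(x,0)$ is the value of $f$ at that peak. The one-dimensional Hardy
inequality and Lemma \ref{lem:energy} give
\[
\sum_{x\in P_i}\sum_{l\ge0}\frac{|U_i(x,l)|^2}{(l+1)^2}\lesssim\eps^2\norm{Hf}^2 .
\]
Since $P_i$ fills a fixed proportion of $I$,
\[
\sum_{x\in I}|U_i(x,l)|^2\lesssim\sum_{x\in I\cap P_i}|U_i(x,l)|^2
+\ell^2\sum_{x\in I}|\nabla U(x,l)|^2 .
\]
Divide by $(l+\ell)^2$ and sum over $l$, $i$ and disjoint blocks. This proves
i), because $d+\eps\asymp\eps(l+1)$ on the hexagon $(x,l)$.

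ii) Tile $\Z\times\N_0$ by squares of side $k=\lceil c/(\mu\eps)\rceil$.
Require that $\alpha$ vanish at the exceptional points and that $U$ have mean
zero on each square. These are at most $\nu+C(1+\mu a)(1+\mu b)$ nontrivial
conditions. If $k=1$ they force $f=0$. Otherwise, Poincar\'e's inequality and
Lemma \ref{lem:energy} give
$\norm f^2\le\sum|U|^2\lesssim k^2\eps^2\mu^2\norm f^2\lesssim c^2\norm f^2$.
So $f=0$ if $c$ is small.

iii) Let $\Delta x$ and $\Delta g$ be the variations of $x$ and $g$ along
$\Sigma$. The missing bonds at $A$-atoms correspond to the peaks. Those at
$B$-atoms correspond to the pairs $c\notin F$, $c\pm(2,0)\in F$, that is, to
the columns with $t(x+1)\ne t(x-1)$. There are $\Delta g+O(1)$ such columns.
The other columns are alternately local maxima and minima of $t$. The sum is
therefore, up to $O(1)$,
\[
\frac{\Delta x-\Delta g}{2}-\Delta g
=\frac1\eps\int_\Sigma\Bigl(\frac{\cos\theta}{\sqrt3}-\sin\theta\Bigr)
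=\frac{2}{\sqrt3\,\eps}\int_\Sigma\sin\Bigl(\frac\pi6-\theta\Bigr),
\]
and the last integrand is $\min_j|\n\cdot e_j|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}
The function $\beta^2$ has sum zero on each elementary triangle of either
sublattice, so
$\langle J_\eps\Phi,J_\eps\Phi'\rangle\to\langle\Phi,\Phi'\rangle$. It
follows that bounded sequences have weakly convergent subsequences. It also
follows that $f_\eps\to\Psi$ implies
$\norm{f_\eps-J_\eps\Phi}\to\norm{\Psi-\Phi}$. Hence scalar products converge
when one factor converges strongly and the other weakly.

Let $f_\eps\to\Psi$, $\lambda\notin\R$ and $u_\eps=(H-\lambda)^{-1}f_\eps$.
Suppose that $u_\eps\rightharpoonup\Xi$ along a subsequence. By
\eqref{taylor}, $(T\oplus\overline T-\lambda)\Xi=\Psi$ in the sense of
distributions. Near $p\in\Gamma_A$, after a symmetry, the boundary satisfies
the hypothesis of Proposition \ref{prop:edge} i) with $\sigma$ independent of
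$\eps$. If $\zeta$ is a smooth cutoff supported near $p$ and $u^B_\eps$ is
the part of $u_\eps$ on the $B$-atoms, then
\[
\norm{\zeta u_\eps^B/(d+\eps)}\lesssim\norm{Hu_\eps}+\norm{u_\eps}\lesssim1 .
\]
Testing against $J_\eps(\zeta\Phi/d)$, we see that the second component of
$\Xi$ in each valley satisfies condition ii) of Lemma \ref{lem:bc} on
$\Gamma_A$. In the same way, the first components vanish on $\Gamma_B$. By
Lemma \ref{lem:sa}, $\Xi=(\mathbf D-\lambda)^{-1}\Psi$, so the whole family
converges weakly. The convergence is strong, since
\[
\operatorname{Im}\lambda\,\norm{u_\eps}^2=\operatorname{Im}\langle f_\eps,u_\eps\rangle
\to\operatorname{Im}\langle\Psi,\Xi\rangle=\operatorname{Im}\lambda\,\norm\Xi^2 .
\]
The Stone--Weierstrass theorem now gives the claim for $\phi$ vanishing at
infinity. The general case follows because
$\norm{(1-\vartheta(|H|/s))f_\eps}\to\norm{(1-\vartheta(|\mathbf D|/s))\Psi}$,
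which is small for large $s$.\qed

\section{Complex scaling and the proof of Theorem \ref{thm:spectrum}}
\label{sec:spectrum}
In this section $W$ is the bounded harmonic function on $\Omega$ with
boundary values $1$ on $\Gamma_A$ and $-1$ on $\Gamma_B$. Let $\widetilde W$
be a harmonic conjugate and put $S=W\sigma_3$.

\begin{lemma}\label{lem:scaling}
For real $t$ we have
$e^{it\widetilde W}De^{-it\widetilde W}=e^{tS}De^{tS}$.
\end{lemma}
\begin{proof}
The function $h=e^{-t(W+i\widetilde W)}$ is holomorphic and bounded, with
bounded inverse. We have
$T\operatorname{diag}(h,1/\bar h)=\operatorname{diag}(1/\bar h,h)\,T$. By
Lemma \ref{lem:bc} ii), multiplication by
$\operatorname{diag}(h,1/\bar h)=e^{-it\widetilde W}e^{-tS}$ maps $\Dom(D)$
onto itself. Thus $De^{-it\widetilde W}e^{-tS}=e^{-it\widetilde W}e^{tS}D$.
\end{proof}

\begin{lemma}\label{lem:compact}
The operator $(S-1)(D+i)^{-1}$ is compact.
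\end{lemma}
\begin{proof}
Let $u_k$ be the first components of a sequence tending weakly to zero in the
graph norm. By symmetry, it suffices to show that $(1-W)u_k\to0$ in $L^2$.
Put
\[
O_\delta=\{z\in\Omega\mid\dist(z,\Gamma_A)>\delta\dist(z,\Gamma_B)\}.
\]
Beurling's estimate states that the harmonic measure at $z$ of
$\partial\Omega\setminus B(z,s)$ is at most $C(d(z)/s)^{1/2}$. Hence
$|1-W|\le C\sqrt\delta$ outside $O_\delta$, and it remains to prove that
$u_k\to0$ in $L^2(O_\delta)$ for fixed $\delta$.

Extend $u_k$ and $\db u_k$ by zero and let $v_k=(\pi z)^{-1}*\db u_k$. By
compactness, $v_k\to0$ in $L^2_{\rm loc}(\C)$. The functions $h_k=u_k-v_k$
are holomorphic outside $\Gamma_A\cup Z$, by Lemma \ref{lem:bc} iii). For a
large disc $\mathcal B$, they are bounded in $L^2(\mathcal B)$ and tend to
zero in $L^2(\mathcal B\setminus\Omega)$.

Let $z\in O_\delta$ and $r=\dist(z,Z)$. Since $\partial\Omega$ is Lipschitz,
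$\dist(z,\Gamma_A)+\dist(z,\Gamma_B)\gtrsim r$, so
$\dist(z,\Gamma_A)\gtrsim r$. There is a path of length $\lesssim r$, at
distance $\gtrsim r$ from $\Gamma_A\cup Z$, that joins $z$ to a point at
distance $\gtrsim r$ from $\Omega$. For $r$ bounded below, this follows from
the connectedness of $\C\setminus(\Gamma_A\cup Z)$. If $z$ is close to
$p\in Z$, then $\Gamma_B$ is adjacent to $p$. In a Lipschitz chart one then
moves inwards, sideways, and out through $\Gamma_B$.

We apply the three circles inequality for $L^2$-norms,
$\norm h_{B(w,2s)}^2\le\norm h_{B(w,s)}\norm h_{B(w,4s)}$, a bounded number
of times along this path, with $s\asymp r$. A bounded number of initial discs
covers each dyadic range of $r$. Summing with H\"older's inequality, we
obtain for some $\kappa\in(0,1)$
\[
\norm{h_k}_{L^2(O_\delta)}\lesssim
\norm{h_k}_{L^2(\mathcal B\setminus\Omega)}^{\kappa}
\norm{h_k}_{L^2(\mathcal B)}^{1-\kappa}\to0.\qedhere
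\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectrum}]
{\it Eigenvalues.} If $D\psi=0$, then $\psi_1$ extended by zero is
holomorphic across $\Gamma_B$, hence zero. Likewise $\psi_2=0$. If
$D\psi=E\psi$ with $E\ne0$, pair the identity
$De^{-it\widetilde W}e^{-tS}\psi=Ee^{-it\widetilde W}e^{tS}\psi$ with $\psi$.
This gives $\langle\psi,e^{-it\widetilde W}\sinh(tS)\psi\rangle=0$. Dividing
by $t$ and letting $t\to0$, we find $\langle\psi,S\psi\rangle=0$. But an
infinite orthonormal sequence of eigenfunctions with bounded eigenvalues
would satisfy $\langle\psi_k,S\psi_k\rangle\to1$, by Lemma \ref{lem:compact}.

{\it Singular continuous spectrum.} We use the method of Aguilar and Combes
\cite{AC}. By Lemma \ref{lem:scaling}, for real $t$ and $\lambda\notin\R$,
\begin{equation}\label{resolvent}
e^{it\widetilde W}(D-\lambda)^{-1}e^{-it\widetilde W}
=e^{-tS}(D-\lambda e^{-2tS})^{-1}e^{-tS}.
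\end{equation}
For $\varphi\in C_c(\Omega,\C^2)$ the vector
$\varphi_t=e^{-tS+it\widetilde W}\varphi$ is entire in $t$. Therefore
\[
\langle\varphi,(D-\lambda)^{-1}\varphi\rangle
=\langle\varphi_{\bar t},(D-\lambda e^{-2tS})^{-1}\varphi_t\rangle
\]
for $\lambda$ near $i$ and all small complex $t$. By Lemma \ref{lem:compact},
$e^{-2tS}-e^{-2t}$ is relatively compact with respect to $D$. By the analytic
Fredholm theorem, $(D-\lambda e^{-2tS})^{-1}$ is meromorphic in the
half-plane $\operatorname{Im}(\lambda e^{-2t})>0$. Taking $t$ imaginary, of
either sign, we continue the left side meromorphically across
$\R\setminus\{0\}$. So the spectral measure of $\varphi$ is absolutely
continuous outside a countable set, and $\sigma_{\rm sc}(D)=\varnothing$.

{\it Essential spectrum.} By Lemma \ref{lem:compact}, the right side of
\eqref{resolvent} differs from $(e^{2t}D-\lambda)^{-1}$ by a compact
operator. Hence $\sigma_{\rm ess}(D)$ is invariant under dilations. It is
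also symmetric, since $\sigma_3D=-D\sigma_3$.

As in \cite{Schmidt,BFSV}, it contains $0$. Indeed, let
$z_k\notin\overline\Omega$ tend to $p\in\Gamma_A$, and let $\zeta$ be a
cutoff equal to $1$ near $p$. The spinors $(\zeta(z)(z-z_k)^{-2},0)$, once
normalized, form a singular Weyl sequence. If $\sigma_{\rm ess}(D)$ were
$\{0\}$, the spectrum would be pure point, and then discrete by the first
step, which is a contradiction. So $\sigma_{\rm ess}(D)=\R$, and the first
two steps give $\sigma_{\rm ac}(D)=\R$.
\end{proof}

\section{Counting edge states}\label{sec:count}
We now assume the hypotheses of Theorem \ref{thm:count} and put
\[
L=\log(1/\eps),\qquad E=\eps^\gamma .
\]
We replace $\Gamma_A$ and $\Gamma_B$ by their closures. They meet exactly in
the set $Z_0$ of armchair points. Let $r\le1$ be smooth and positive outside
$Z_0$, and equal to $\dist(\cdot,Z_0)$ near $Z_0$. Put $\rho=r+\eps$. For
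small $\delta>0$ let
\[
\Sigma^A_\delta=\{z\mid\dist(z,\Gamma_A)+\sqrt\eps\le\delta\rho(z)\},
\]
and define $\Sigma^B_\delta$ similarly. Let $X_\delta$ consist of the
$A$-atoms in $\Sigma^A_\delta$ and the $B$-atoms in $\Sigma^B_\delta$. This
is where the edge states live. We write $\Theta_\delta$ for multiplication by
the indicator function of $\Omega_\eps\setminus X_\delta$.

Near $p\in Z_0$ we use polar coordinates $(r,\theta)$, with $\theta=0$
tangent to $\Gamma_A$ and $\theta=\pi/2$ pointing into $\Omega$. Fix a small
$c_0>0$ and a function $\chi$ with values in $[-1,1]$, smooth outside $Z_0$
and depending only on $\theta$ near $Z_0$, such that $\chi=1$ where
$\dist(\cdot,\Gamma_A)<c_0r$ and $\chi=-1$ where
$\dist(\cdot,\Gamma_B)<c_0r$.

A large parameter $K$ will also appear. Constants implied by $\lesssim$ and
$O$ may depend on $\delta$ and $K$, while those written $C$ or $c$ do not.
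All constants are locally uniform in $\gamma$.

\subsection{A harmonic weight}
From now on, $W$ is the harmonic function on $\Omega$ with boundary values
\[
W=\pm\tfrac12\bigl(1-\vartheta(r/\sqrt\eps)\bigr)\log\frac1{Er},
\]
with the sign $+$ on $\Gamma_A$ and $-$ on $\Gamma_B$. We extend it to a
neighbourhood of $\overline\Omega$ by even reflection. Define
\[
M=\rho^{1/2}e^{\tau W},\qquad R=MHM,\qquad H_W=e^{\tau W}He^{\tau W}.
\]

\begin{lemma}\label{lem:weight}\
\begin{enumerate}
\item $|\nabla W|\le CL/(r+\sqrt\eps)$.
\item $M^2\le C/E$ on $\Omega_\eps$, and $M^2\ge c\,\eps^{C\delta}/E$ on
$X_\delta$.
\item $\int_\Omega\nabla\chi\cdot\nabla W=\frac m\pi(\gamma+\frac14)L^2+O(L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $|W|\le CL$. After rescaling a disc of radius $c(r+\sqrt\eps)$ to
unit size, the boundary values have $C^2$-norm at most $CL$. So i) follows
from the standard gradient estimates.

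On $\overline\Omega$ we have
$\prod_{p\in Z_0}|z-p-\sqrt\eps\,\n(p)|\asymp r+\sqrt\eps$, and the logarithm
of this product is harmonic. The maximum principle gives
$e^{2|W|}\le C/(E(r+\sqrt\eps))$, hence the first bound in ii). The second
follows from i), by comparison with the nearest point of $\Gamma_A$ or
$\Gamma_B$.

By i), the regions $r\le4\sqrt\eps$ and $r\ge c/2$ contribute $O(L)$ to iii).
Near $p\in Z_0$ we compare $W$, on $\Omega\cap\{2\sqrt\eps<r<c\}$, with the
harmonic function $W_0=(\frac12-\frac\theta\pi)\log\frac1{Er}$. The
difference is $O(Lr)$ on $\partial\Omega$ and $O(L)$ on the two circular
arcs. The harmonic barriers $r^{\pm1/2}\cos(\theta/2-\pi/4)$ give
\[
|W-W_0|\lesssim L\bigl(r^{1/2}+(\sqrt\eps/r)^{1/2}\bigr).
\]
By interior estimates, $r|\nabla(W-W_0)|$ obeys the same bound on the support
of $\nabla\chi$, for $4\sqrt\eps<r<c/2$. So we may replace $W$ by $W_0$, with
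an error $O(L)$. Each $p\in Z_0$ then contributes
\[
\frac2\pi\int_{4\sqrt\eps}^{c/2}\log\frac1{Er}\,\frac{dr}r
=\frac1\pi\Bigl(\gamma+\frac14\Bigr)L^2+O(L).\qedhere
\]
\end{proof}

\subsection{Localization at the edge}
We first show that $R$ has few states of low energy outside $X_\delta$.

\begin{proposition}\label{prop:few}
For $\mu\ge1$, the operator $\Theta_\delta R^2\Theta_\delta$ on
$\Ran\Theta_\delta$ has $O(L^{3/2}\mu^2)$ eigenvalues in $[0,\mu^2]$.
\end{proposition}
\begin{proof}
The sublattices decouple, so we consider functions on the $B$-atoms. We
discard the $O(1)$ atoms with $\rho\lesssim\eps$. We cover the others by
discs $\mathcal B_i$ of bounded overlap, with $O(1)$ discs for each dyadic
range of $\rho$, hence $O(L)$ in all. The radius of $\mathcal B_i$ is a small
multiple, depending on $\delta$, of the value $\rho_i$ of $\rho$ at its
centre. Each disc is either centred on $\partial\Omega$, or is interior,
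meaning that its double lies in $\Omega$.

For a subordinate partition with $\sum\zeta_i^2=1$ and
$|\nabla\zeta_i|\lesssim1/\rho_i$, we have
$\sum\norm{R\zeta_if}^2\lesssim\norm{Rf}^2+\norm f^2$. By the min-max
principle, it suffices to add up the counts for functions supported in the
single discs, with $\mu$ multiplied by a constant.

Discs centred on $\Gamma_B$ lie in $\Sigma_\delta^B$, and can be ignored,
unless $\rho_i\lesssim\sqrt\eps$. After a symmetry, Section \ref{sec:graph}
applies to all the remaining boundary discs, and each has $O(1)$ exceptional
points. Indeed, on $\Gamma_A$ these occur only next to the finitely many sign
changes of $g'$. If $\rho_i\lesssim\sqrt\eps$, we may assume $g'>0$. An
exceptional point $(x,y)$ then satisfies $\omega(x+3)<k\le\omega(x)$ with
$k=(x-3y)/2\in\Z$, and $\omega=(x-3g)/2$ has at most two monotone pieces and
oscillation $O(\rho_i^2/\eps)=O(1)$. For interior discs we use an artificial
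flat boundary.

Fix a disc, divide all lengths by $\rho_i$, and absorb $\rho^{1/2}$ into $f$.
The bond length becomes $h=\eps/\rho_i$. We must bound the maximal dimension
$n_i(\mu)$ of a space on which $\norm{H_Wf}\le\mu\norm f$. By Lemma
\ref{lem:weight} i),
\[
\norm{(H_W-H)f}\lesssim\min(L,L\rho_i/\sqrt\eps)\norm f .
\]
If $\rho_i\le\sqrt\eps/L$ or $\mu\ge L$, Proposition \ref{prop:edge} ii)
gives $n_i(\mu)\lesssim\mu^2$. We may therefore assume that
$h\le L\sqrt\eps$ and $\mu\lesssim L$.

{\it Step 1: for fixed $q$, the count for functions supported in
$\Omega\cap\{d\ge L^{-q}\}$ is $O(\mu^2)$.} Let $\varphi_s$ be a standard
mollifier at scale $s=h^{1/3}$, and put
\[
If=h\sum_z\bar\beta(z)f(z)\varphi_s(\cdot-z).
\]
Then $\norm{If}_{L^2}\lesssim\norm f$. The symbol of $H$ vanishes only at
$\pm\boldsymbol k/h$ modulo the dual lattice, and its modulus is comparable
to the distance from these points. By Plancherel's theorem,
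\[
\norm f\lesssim\norm{If}+\norm{I\bar f}+s\norm{Hf},
\]
and the last term can be absorbed since $sL\to0$. Near the support of $f$,
the first two derivatives of $W$ are $O(L^{q+1})$. Apply \eqref{taylor} to
$e^W$ times a translate of $\varphi_s$, and commute $\partial_zW$ with the
mollifier. This gives
\[
\norm{IH_Wf+2i(\partial_z-\partial_zW)If}
\lesssim(h/s^2+sL^{q+1})\norm f\lesssim\norm f .
\]
The same holds for $\bar f$, because $H_W$ is real. With a local harmonic
conjugate $\widetilde W$, we have
$\partial_z-\partial_zW=e^{i\widetilde W}\partial_ze^{-i\widetilde W}$. Also
$\norm{\nabla v}=2\norm{\partial_zv}$ for compactly supported $v$. Thus the
linear map
\[
f\mapsto v=\bigl(e^{-i\widetilde W}If,\ e^{i\widetilde W}\overline{I\bar f}\,\bigr)
\]
is injective, and $\norm{\nabla v}\lesssim\mu\norm v$. The claim follows from
the Weyl bound for the Dirichlet Laplacian on a disc. In particular,
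$n_i(\mu)\lesssim\mu^2$ for interior discs.

{\it Step 2: for boundary discs, $n_i(\mu)\lesssim\mu^2+L^{4/3}$.} Localize
once more, at $d\asymp L^{-2/3}$. This replaces $\mu$ by $O(\mu+L^{2/3})$.
Step 1 applies to the inner part. In the boundary layer we have
$\norm{Hf}\lesssim L\norm f$, so Proposition \ref{prop:edge} ii) gives the
count $O(L\cdot L^{1/3})$.

{\it Step 3: there is $q$ such that $n_i(\mu)\lesssim\mu^2$ for boundary
discs with $L^q\sqrt\eps\le\rho_i\le c$.} Put $y_0=L^{-q}$. Since the
curvature does not vanish on $Z_0$, Proposition \ref{prop:edge} i) applies
with $\sigma\asymp\rho_i$. As $h/\sigma\lesssim y_0$, it gives
$\norm{f/(d+y_0)}\lesssim\norm{Hf}$. Let $a>0$, $q=1+1/a$ and
\[
\zeta=(1+d/y_0)^{-a}\,\vartheta(Ld/a).
\]
Then $|\nabla\zeta|\le a\zeta/(d+y_0)+C_a$, and $L\le3a/(d+y_0)$ on the
support of $\zeta$. Since $h\ll y_0$, we obtain
\[
\Bigl\|\frac{\zeta f}{d+y_0}\Bigr\|
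\lesssim\norm{H_W\zeta f}+L\norm{\zeta f}
\lesssim\norm{H_Wf}+a\Bigl\|\frac{\zeta f}{d+y_0}\Bigr\|+C_a\norm f ,
\]
with implied constants independent of $a$. Fix $a$ so small that the middle
term is absorbed. Then
$\norm{\mathbf 1_{\{d\le3y_0\}}f}\lesssim y_0\mu\norm f=o(\norm f)$. So
$f'=(1-\vartheta(d/y_0))f$ satisfies $\norm{f'}\ge\norm f/2$ and
$\norm{H_Wf'}\lesssim\mu\norm{f'}$, and Step 1 applies.

Step 2 is needed for only $O(\log L)$ discs. The total count is therefore
$O(L\mu^2+L^{4/3}\log L)$.
\end{proof}

For $K\ge1$, define
\[
\Pi=\mathbf 1_{[-K,K]}(R),\qquad G=R^{-1}(1-\Pi),\qquad
V=\tfrac12\tau[\chi,R].
\]
Then $\Pi$ commutes with $\tau$, $G$ anticommutes with $\tau$, and
$\norm G\le1/K$. For a bond joining an $A$-atom $a$ to a $B$-atom $b$,
\[
V(a,b)=V(b,a)=\tfrac12(\chi(a)-\chi(b))R(a,b).
\]
Hence $\norm V\le C$. We write $\norm\cdot_p$ for the Schatten norms.

\begin{lemma}\label{lem:trace}
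For every small $\delta$ we have $\Tr\Theta_\delta\Pi\lesssim L^{3/2}$.
\end{lemma}
\begin{proof}
Let $\Delta=1+\Theta_\delta R^2\Theta_\delta$ on $\Ran\Theta_\delta$. By
Proposition \ref{prop:few}, $\norm{\Delta^{-1/2}}_4\lesssim L^{3/8}$. If $Y$
has range in $\Ran\Theta_\delta$, then $Y^*\Delta Y=Y^*Y+(RY)^*RY$. So
H\"older's inequality gives
\begin{equation}\label{schatten}
\norm Y_4\lesssim L^{3/8}(\norm Y+\norm{RY}),\qquad
\norm Y_2\lesssim L^{3/8}(\norm Y_4+\norm{RY}_4).
\end{equation}
Let $\Pi_A=\frac12(1+\tau)\Pi$. Choose $\zeta$ equal to $0$ on
$\Sigma^A_\delta$ and to $1$ outside $\Sigma^A_{2\delta}$, with
$|\nabla\zeta|\lesssim1/\rho$. For $Y=\zeta\Pi_A$ we have
\[
RY=\zeta R\Pi_A+[R,\zeta]\Theta_{\delta/2}\Pi_A,\qquad
\norm{[R,\zeta]}\lesssim1,
\]
and similarly on the $B$-atoms. The first bound in \eqref{schatten} gives
$\norm{\Theta_\delta\Pi}_4\lesssim L^{3/8}$ for every small $\delta$.

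Next, $2R=\{1-\tau\chi,R\}+2V$, and both $1-\tau\chi$ and $V$ annihilate
functions supported in $X_\delta$. Multiplying by $\Pi$ on both sides, we get
$\norm{R\Pi}_4\lesssim\norm{\Theta_\delta\Pi}_4\lesssim L^{3/8}$. The second
bound in \eqref{schatten} now yields
$\norm{\Theta_{2\delta}\Pi}_2\lesssim L^{3/4}$.
\end{proof}

\subsection{A trace formula and the proof of Theorem \ref{thm:count}}
Let $\mathcal N(\gamma)$ denote the sum of the two explicit terms in Theorem
\ref{thm:count}.

\begin{proposition}\label{prop:index}
We have $|\Tr\Pi-\mathcal N(\gamma)|\le CL^2/K+O(L^{3/2})$.
\end{proposition}
\begin{proof}
Since $RG=GR=1-\Pi$ and $G\tau=-\tau G$, cyclicity of the trace gives
$\Tr VG=\Tr\tau\chi(1-\Pi)$. As $\tau\chi=1$ on $X_\delta$, Lemma
\ref{lem:trace} shows that
\begin{equation}\label{index}
\Tr\Pi=\sum_z\tau(z)\chi(z)-\Tr VG+O(L^{3/2}).
\end{equation}
Let $\mathcal Y$ be the set of atoms with $r\ge L^{3/4}\eps$ and
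$d\ge c_0r/2$. Replacing $V$ by
$\mathbf 1_{\mathcal Y}V\mathbf 1_{\mathcal Y}$ changes $O(L^{3/2})$ bounded
matrix entries, so \eqref{index} remains valid. We make this replacement.

We compute $\Tr VG$ with a parametrix. For $w\in\mathcal Y$, let $k_w$ be the
fundamental solution of Lemma \ref{lem:fund} with
$b_j=-\eps\nabla W(w)\cdot e_j$. Put $s_w=\rho(w)/\sqrt L\gg\eps$ and
\[
Q(z,w)=\rho(z)^{-1/2}\rho(w)^{-1/2}\,k_w(z)\,\vartheta(|z-w|/s_w).
\]
For $w\notin\mathcal Y$ put $Q(z,w)=0$. Interior estimates give
$|\nabla^2W|\le CL/(r(r+\sqrt\eps))\le Cs_w^{-2}$ for $|z-w|\le3s_w$. There
the entries of $H_W$ differ from the constants $t_j$ of Lemma \ref{lem:fund}
by at most $C(|z-w|+\eps)s_w^{-2}$. Therefore
\[
RQ=\mathbf 1_{\mathcal Y}+\Err,\qquad
|\Err(z,w)|\le C\eps^2s_w^{-2}\,\mathbf 1_{\{|z-w|\le3s_w\}},\qquad
\sum_z|Q(z,w)|\le\frac{C}{\sqrt L}.
\]
By Schur's test, $\norm Q+\norm\Err\le C$. Since
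$\sum_w\eps^2s_w^{-2}\le CL^2$, we also have
\[
\norm\Err_2^2\le CL^2,\qquad|\Tr VQ^*\Err|\le CL^{3/2}.
\]
We have $G\mathbf 1_{\mathcal Y}=Q-\Pi Q-G\Err$. Inserting the adjoint of
this identity in its last term, we obtain
\[
\Tr VG=\Tr VQ-\Tr V\Pi Q-\Tr VQ^*\Err+\Tr VQ^*\Pi\Err+\Tr V\Err^*G\Err .
\]
The last term is at most $CL^2/K$ in modulus. The ranges of $V$, $Q$ and
$\Err$ lie in $\Ran\Theta_\delta$ for small $\delta$. So the two terms
containing $\Pi$ are $O(L^{3/2})$, by Lemma \ref{lem:trace}.

It remains to evaluate $\Tr VQ$. We sum over the bonds $b=a+\eps e_j$ and use
Lemma \ref{lem:fund}. Up to $O(L^{3/2})$, this gives
\begin{align*}
\Tr VQ&=\sum_{\text{bonds}}(\chi(a)-\chi(b))
\Bigl(\frac13-\frac{\sqrt3}{\pi}\,\eps\nabla W(a)\cdot e_j\Bigr)\\
&=\frac13\sum_z\tau(z)\chi(z)\deg z+\frac1\pi\int_\Omega\nabla\chi\cdot\nabla W .
\end{align*}
Here we used that $\sum_j(u\cdot e_j)(v\cdot e_j)=\frac32u\cdot v$ and that a
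unit cell has area $3\sqrt3\eps^2/2$. By the bounds on $\nabla W$ and
$\nabla^2W$, the errors from Taylor's formula and from the Riemann sum total
$O(\sqrt\eps L^3)$. Inserting this in \eqref{index}, we get
\[
\Bigl|\Tr\Pi-\frac13\sum_z\tau\chi\,(3-\deg z)
+\frac1\pi\int_\Omega\nabla\chi\cdot\nabla W\Bigr|\le \frac{CL^2}{K}+O(L^{3/2}).
\]
The integral is given by Lemma \ref{lem:weight} iii). The sum is given by
Proposition \ref{prop:edge} iii), applied to finitely many arcs of $\Gamma_A$
and, with $A$ and $B$ exchanged, of $\Gamma_B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
{\it Upper bound.} If $\norm{HMf}\le\lambda E\norm{Mf}$, then Lemma
\ref{lem:weight} ii) gives
$\norm{Rf}\le\lambda E\norm M^2\norm f\le C\lambda\norm f$. Hence
$N_\eps(\lambda E)\le\Tr\Pi$ for $K\ge C\lambda$. Apply Proposition
\ref{prop:index}, and let first $\eps\to0$ and then $K\to\infty$.

{\it Lower bound.} Write $\Theta=\Theta_\delta$. Consider those
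$f\in\Ran\Pi_A$ for which $\Theta Rf$ is orthogonal to the eigenvectors of
$\Theta R^2\Theta$ with eigenvalue at most $16K^2$. By Proposition
\ref{prop:few} and Lemma \ref{lem:trace}, they contain a subspace of
codimension $O(L^{3/2})$ in $\Ran\Pi_A$ on which
$\norm{\Theta f}\le\norm f/4$. For $f$ in this subspace, put
\[
f'=f-R(\Theta R^2\Theta)^{-1}\Theta Rf .
\]
Then $f'$ is supported on $A$-atoms, $\Theta Rf'=0$, and
$\norm{f'-f}\le\norm{\Theta Rf}/(4K)\le\norm f/4$. In particular,
$\norm{(1-\Theta)f'}\ge\norm f/2$.

Choose $\zeta$ equal to $0$ on $\Sigma^B_\delta$ and to $1$ outside
$\Sigma^B_{2\delta}$, with $|\nabla\zeta|\lesssim1/\rho$. Then
$\zeta Rf'=0$. So $R\zeta f'=[R,\zeta]f'$ is supported in $X_{3\delta}$ and
has norm $O(\norm f)$. Moreover, $\zeta=1$ on $\Sigma^A_\delta$. By Lemma
\ref{lem:weight} ii), the function $u=M\zeta f'$ satisfies
\[
\norm u^2\gtrsim\eps^{C\delta}E^{-1}\norm f^2,\qquad
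\norm{Hu}^2=\norm{M^{-1}R\zeta f'}^2\lesssim\eps^{-C\delta}E\norm f^2 .
\]
The same construction works on the $B$-atoms. We obtain a space of dimension
at least $\Tr\Pi-O(L^{3/2})$ on which
$\norm{Hu}\lesssim\eps^{\gamma-C\delta}\norm u$.

Apply this with some $\gamma'>\gamma$ in place of $\gamma$, and with $\delta$
so small that $\gamma'-C\delta>\gamma$. For small $\eps$, Proposition
\ref{prop:index} gives
\[
N_\eps(\lambda\eps^\gamma)\ge\mathcal N(\gamma')-CL^2/K-O(L^{3/2}).
\]
Letting $\eps\to0$, then $K\to\infty$ and $\gamma'\to\gamma$ completes the
proof.
\end{proof}

\appendix
\section{A fundamental solution on the lattice}
The value at the neighbours in the following lemma is the edge probability of
the honeycomb dimer model \cite{Kenyon,CKP}. We include the short proof.

\begin{lemma}\label{lem:fund}
Let $b\in\R^3$ be small, with $b_0+b_1+b_2=0$. Let $H^b$ be the symmetric
operator on the whole honeycomb lattice with entry
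$t_j=\frac2{3\eps}e^{b_j}$ on the bonds parallel to $e_j$. For each atom $w$
there is a function $k_w$ on the other sublattice with $H^bk_w=\delta_w$ and
$|k_w(z)|\le C\eps^2/|z-w|$. If $z$ is the neighbour of $w$ along $e_j$, then
\[
t_jk_w(z)=\frac13+\frac{\sqrt3}{\pi}\,b_j+O(|b|^2).
\]
\end{lemma}
\begin{proof}
By scaling and symmetry, we may assume that $\eps=1$ and that $w$ is a
$B$-atom. Put $P(\xi)=\sum_jt_je^{-i\xi\cdot e_j}$, and let $k_w(z)$ be the
mean of $e^{i\xi\cdot(z-w)}/P(\xi)$ over the dual torus. The function $P$
vanishes when its three terms form a triangle. This happens at two points,
and both zeros are nondegenerate, uniformly for small $b$. So the mean exists
and $H^bk_w=\delta_w$. Decompose the torus smoothly into pieces at distance
about $2^{-l}$ from the zeros. After two integrations by parts, each piece
contributes at most $C2^{-l}(1+2^{-l}|z-w|)^{-2}$. Summing over $l$ gives the
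decay.

Next, $t_0k_w(w-e_0)$ is the mean of $t_0u_0/(t_0u_0+t_1u_1+t_2u_2)$ over
$|u_0|=|u_1|=|u_2|=1$. The mean over $u_0$ equals $1$ if
$|t_1u_1+t_2u_2|<t_0$, and $0$ if the reverse inequality holds. The result is
therefore $\theta_0/\pi$, where $\theta_j$ is the angle opposite to $t_j$ in
the triangle with sides $t_0,t_1,t_2$. By the law of sines,
$\theta_j=\pi/3+\sqrt3\,b_j+O(|b|^2)$.
\end{proof}

\end{document}
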